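\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\mi}{\mathrm i}\newcommand{\me}{\mathrm e}
\newcommand{\eps}{\varepsilon}\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}\newcommand{\fB}{\mathfrak B}
\newcommand{\bE}{\mathbf E}\newcommand{\bY}{\mathbf Y}
\newcommand{\be}{\mathbf e}\newcommand{\Lie}{\mathcal L}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
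\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\mes}{mes}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Quasi-periodic solutions of the Einstein--scalar field equations near anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the spherically symmetric Einstein--massless scalar field equations with negative cosmological constant, in $3+1$ dimensions, have smooth solutions arbitrarily close to anti-de Sitter space which are quasi-periodic in time with two independent frequencies. The frequency vectors fill a set of positive measure. The solutions are reducible, and linearly stable in spherical symmetry. No external parameter is used.
\end{abstract}

\textbf{Keywords.} KAM, reducibility, T\"oplitz--Lipschitz property, anti-de Sitter space.

\textbf{2020 Mathematics Subject Classification:} 37K55, 83C05, 35Q76.

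\section{Introduction and Main Result}

KAM theory constructs quasi-periodic solutions of a nonlinear equation and reduces the linearized equation to constant coefficients. For PDEs it began with Kuksin \cite{Ku} and Wayne \cite{Wa}. The frequencies $\Omega_j$ of a wave equation grow only linearly, so each Fourier mode $k$ produces infinitely many small divisors $k\cdot\omega+\Omega_i-\Omega_j$. P\"oschel \cite{Po} controlled them when the frequency corrections decay. The T\"oplitz--Lipschitz property of Eliasson and Kuksin \cite{EK} was adapted to derivative wave equations by Berti, Biasco and Procesi \cite{BBP}. Lou \cite{Lou} isolated a simple form of the mechanism. If the perturbation has limits along the diagonals of its matrix, attained at the rate $1/j$, then this persists along the KAM iteration, and all but finitely many non-resonance conditions for a given $k$ follow from conditions at $j=\infty$. Linear Klein--Gordon equations with perturbations of maximal order were reduced by Berti, Feola, Procesi and Terracina \cite{BFPT}. Chatzikaleas and Smulevici \cite{CS3} treated their principal part by null coordinates.

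We apply this mechanism to the Einstein--scalar field equations in $3+1$ dimensions,
\begin{equation}\label{ESF}
\mathrm{Ric}(\mathbf g)+3\mathbf g=2\,d\phi\otimes d\phi,\qquad \Box_{\mathbf g}\phi=0,
\end{equation}
with $\phi$ real. For $0<\rho<\pi/2$ and a mass function $m$, put
\[
\mu=\tan^2\rho,\quad \nu=\frac{\cos^3\rho}{\sin\rho},\quad W=-\nu'=\frac1{\sin^2\rho}+\cos2\rho,\quad A=1-\nu m,\quad G=\frac{Wm}{A}.
\]
For the spherically symmetric metric $\mathbf g=\cos^{-2}\rho\,\big(A^{-1}(d\rho^2-\me^{2q}d\tau^2)+\sin^2\rho\,\mathbf g_{S^2}\big)$, the equations \eqref{ESF} become (see \cite{BR})
\begin{equation}\label{polar}
\begin{gathered}
(\me^{-q}\phi_\tau)_\tau=\mu^{-1}(\mu\me^q\phi_\rho)_\rho,\qquad q_\rho=G,\\
m_\rho=\mu A(\phi_\rho^2+\me^{-2q}\phi_\tau^2),\qquad m_\tau=2\mu A\phi_\rho\phi_\tau .
\end{gathered}
\end{equation}
We require $m=0$ at the centre. At the conformal boundary $\rho=\pi/2$ we impose $q=0$ and the reflecting condition $\phi=O(\cos^3\rho)$. The zero solution is anti-de Sitter space (AdS). Its normal modes are
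\begin{equation}\label{modes}
\me^{\mi b\tau}e_b(\rho),\qquad e_b=\cos b\rho-b\cot\rho\,\sin b\rho,\qquad b=\pm3,\pm5,\pm7,\dots
\end{equation}

Bizo\'n and Rostworowski \cite{BR} found numerically that AdS is unstable, and Moschidis \cite{Mo} proved instability for massless Vlasov matter. Nevertheless, islands of stability are expected near AdS \cite{DHMS}. Maliborski and Rostworowski \cite{MR} constructed time-periodic solutions formally and numerically. Balasubramanian et al.\ \cite{BBGLL} and Green et al.\ \cite{GMLL} found two-frequency solutions of the resonant approximation of \eqref{polar} and proposed them as the centres of the islands. Choptuik, Santos and Way \cite{CSW} computed multi-frequency solutions for a complex field. There are rigorous constructions of periodic solutions for semilinear models \cite{CS1,CS2,BLS}, and for the Einstein equations driven by periodic boundary data \cite{Ch}. The interaction coefficients of the Einstein--scalar field system are studied in \cite{CS4}. As far as we know, it was open whether \eqref{polar} has any exact solution with more than one frequency. We show that it does.

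There are two obstacles. First, the system is quasi-linear, nonlocal and singular at both ends, and its frequency corrections grow linearly in $b$. Its limit at $b=\infty$ is transport along light rays. We normalize this limit by working in conformal coordinates, and we use general covariance to separate the scalar degree of freedom. What remains satisfies the $1/b$ bound required by the mechanism of \cite{Lou}. We use that mechanism, but not the theorem of \cite{Lou}. Second, the system is completely resonant and has no parameter. We compute the first frequency corrections in closed form. The non-resonance conditions then follow from the primes in their denominators, and the twist condition from the transcendence of $\log2$.

\begin{theorem}\label{main}
For all small $h>0$ there is a closed set $\cO_\infty\subset[h,2h]^2$, with $\mes([h,2h]^2\setminus\cO_\infty)=O(h^3)$, with the following property. For $(\eps^2,\delta^2)\in\cO_\infty$ there are a Diophantine vector
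\[
\omega=(3,5)+\eps^2\big(108\log2-\tfrac{153}2,\ 180\log2-\tfrac{351}2\big)+O(h^2)
\]
and smooth functions $\rho,\phi,m$ of $(\theta,x)\in\mathbb T^2\times[0,\pi/2]$, analytic in $\theta$, such that for $\theta=\omega t$ the field $\phi$ and the metric
\[
\mathbf g=\frac1{\cos^2\rho}\Big(\frac{\rho_x^2-\rho_t^2}{A}(dx^2-dt^2)+\sin^2\rho\,\mathbf g_{S^2}\Big)
\]
solve \eqref{ESF} for all $t\in\mathbb R$. Moreover:
\begin{description}
\item[(i)] $\cos^2\rho\;\mathbf g$ and $\phi/\cos^3\rho$ are smooth at the centre $x=0$ and up to the conformal boundary $x=\pi/2$. The functions $\rho-x$, $\phi$ and $A-1$ are $O(h^{1/2})$ in $C^1$.
\item[(ii)] $\phi=\eps\big(e_3(\rho)\cos\omega_1t'+\delta e_5(\rho)\cos\omega_2t'\big)+O(h^{3/2})$, where $t'-t$ is a small smooth function of $(\omega t,x)$.
\item[(iii)] The plane curve traced at the centre by $\phi$ and its proper time derivative is dense in a non-empty open set. In particular the solution is not periodic in any time coordinate.
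\item[(iv)] The vectors $\omega$ form a set of positive Lebesgue measure.
\end{description}
\end{theorem}

After the gauge is fixed, the linearized spherically symmetric equations take the form $z_t=\cA(\omega t)z$ of Proposition \ref{TL}. The two phase shifts of the solution give quasi-periodic solutions $z_1,z_2$ of this equation.

\begin{corollary}\label{stab}
For the solutions of Theorem \ref{main}, the equation $z_t=\cA(\omega t)z$ is reducible to constant coefficients in the energy space. For each solution $z$ of finite energy there are constants $c_1,c_2$ such that $z-t(c_1z_1+c_2z_2)$ is almost periodic, and in particular bounded, in the energy space.
\end{corollary}

We make no claim about three or more frequencies, or about nonlinear stability. Both results are deduced in Section \ref{App} from the KAM Theorem \ref{KAM}.

\section{Functional setting}

\subsection{Conformal coordinates}

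Consider fields $\bY=(\rho,\alpha,\phi,m)$ on a strip, where $\alpha$ is a $1$-form with $d\rho\wedge\alpha\ne0$. Define $\Phi,\Pi$ by $d\phi=\Phi\,d\rho+\Pi\,\alpha$, and put $\Theta=\mu\big((\Phi^2+\Pi^2)d\rho+2\Phi\Pi\,\alpha\big)$ and
\[
\bE_1=d\alpha-G\,d\rho\wedge\alpha,\qquad \bE_2=d\big(\mu(\Pi\,d\rho+\Phi\,\alpha)\big),\qquad \bE_3=dm-A\Theta .
\]
Take $\tau$ constant on the curves $\alpha=0$, with $d\tau=\alpha$ along $\rho=\pi/2$. Then $\alpha=\me^qd\tau$, and $\bE=0$ is exactly \eqref{polar}. From $d^2\phi=0$ one gets $d\Theta=2\Pi\,\bE_2-2\mu\Phi\Pi\,d\alpha$. Since $dA=Wm\,d\rho-\nu\,dm$, this gives
\begin{equation}\label{bianchi}
d\bE_3=\nu\,\bE_3\wedge\Theta-2A\Pi\,\bE_2+2A\mu\Phi\Pi\,\bE_1 .
\end{equation}

We use coordinates $(t,x)\in\mathbb R\times[0,\pi/2]$ in which $\alpha=\rho_xdt+\rho_tdx$. All fields are functions of $(\theta+\omega t,x)$, so $\pa_t=\omega\cdot\pa_\theta$. The unknowns are $\omega\in\mathbb R^2$ and $Y=(\eta,\phi)$, where $\rho=x+\eta$. With $J=\rho_x^2-\rho_t^2$ we have
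\[
\Phi=\frac{\rho_x\phi_x-\rho_t\phi_t}J,\qquad \Pi=\frac{\rho_x\phi_t-\rho_t\phi_x}J,\qquad \Theta_1:=\Theta(\pa_x)=\mu(\Phi\phi_x+\Pi\phi_t).
\]
We always define $m$ by the linear equation $m_x=(1-\nu m)\Theta_1$, $m|_{x=0}=0$. Then $\bE_3=Q\,dt$, and $\bE_j=E_j\,dt\wedge dx$ for $j=1,2$, where
\begin{equation}\label{E}
E_1=\Box\rho+GJ,\qquad E_2=(\mu\phi_t)_t-(\mu\phi_x)_x,\qquad \Box=\pa_t^2-\pa_x^2 .
\end{equation}
By \eqref{bianchi},
\begin{equation}\label{Q}
Q_x+\nu\Theta_1Q=2A\Pi E_2-2A\mu\Phi\Pi E_1,\qquad Q|_{x=0}=0 .
\end{equation}
It therefore suffices to solve $E(Y,\omega):=(E_1,E_2)=0$.

\subsection{Spaces and norms}

Write $s=\sin x$ and $c=\cos x$. For a weight $w$, let $[w]$ be the Banach space of continuous functions $f$ on $(0,\pi/2)$ with norm $\sup|f/w|$. Define
\begin{align*}
\cY_0&=\{(\eta,\phi):\ \eta_x\in[1],\ \phi_x\in[sc^2],\ \eta(0)=\eta(\tfrac\pi2)=\phi(\tfrac\pi2)=0\},&\cF_0&=\pa_x([1]\times[s^3]),\\
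\cY_1&=\{(\eta,\phi)\in\cY_0:\ \eta_{xx}\in[sc],\ (\tan^2x\;\phi_x)_x\in[s^2]\},&\cF_1&=[sc]\times[s^2].
\end{align*}
The space $\cF_0\supset\cF_1$ consists of distributions and has the quotient norm.

Our functions take values in a Banach space. They are analytic in a strip $|\mathrm{Im}\,\theta|<r$, and Lipschitz in a parameter $\xi=(\eps^2,\delta^2)$ from a subset of $[h,2h]^2$. Their norm is the supremum plus the Lipschitz constant in $\xi$. Given $0<\sigma<1$, we write $a\lesssim b$ if $a\le(\sigma h)^{-C}b$, where $C$ is an absolute constant, $h$ is small, and the norm on the left is taken on a strip narrower by $C\sigma$. Cauchy estimates in $\theta$ are of this form.

\begin{lemma}\label{weights}
Let $Y$ and $\pa_\theta Y$ be small in $\cY_0$. Then $\sin\rho/s$, $\cos\rho/c$, $J$ and $A$ are close to $1$ in $[1]$, and
\[
\rho_t\in[sc],\quad \phi,\Pi\in[c^3],\quad \Phi,G\in[sc^2],\quad \Theta_1\in[s^2c^2],\quad m\in[s^3],
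\]
\[
\mathcal N(Y,\omega):=(\eta_{tt}+GJ,\ (\mu\phi_t)_t)\in\cF_1,\qquad E\in\cF_0 .
\]
If they are small in $\cY_1$, then also $E\in\cF_1$, $J_x\in[sc]$, $\phi_{xx},\Phi_x\in[c]$, $\Pi_x\in[c^2]$, and the functions $A_x$, $(\mu/\tan^2x)_x$ and
\[
V:=\frac{\Box\tan\rho}{\tan\rho}+\frac2{c^2}=\frac{\Box\rho}{\sin\rho\cos\rho}-\frac{2J}{\cos^2\rho}+\frac2{c^2}
\]
lie in $[1]$. In the indicated spaces, all these quantities are analytic in $(\omega,Y,\pa_\theta Y)$ and affine in $\pa_\theta^2Y$. In the second case $\|Q\|_{[s^3]}\lesssim\|E\|_{\cF_1}$.
\end{lemma}

\begin{proof}
The quotient $\eta/(sc)$ is bounded in the first case and has a bounded derivative in the second. The functions $\sin\rho/s$ and $\cos\rho/c$ are analytic functions of $x$ and this quotient. Every assertion except the one on $V$ now follows by multiplying weights and integrating the equations for $m$ and $Q$. For $V$ we need $c\rho_x-\cos\rho\in[c^3]$. This function vanishes at $\pi/2$, and its derivative is $c\rho_{xx}+\rho_x(\sin\rho-s)\in[c^2]$.
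\end{proof}

A Newton step will lose one $x$-derivative. The next lemma restores it.

\begin{lemma}\label{regain}
Let $Y,\pa_\theta Y$ be small in $\cY_1$, and let $\Delta\le(\sigma h)^C$ with $C$ large. Suppose that
\[
\|E(Y,\omega)\|_{\cF_1}+\|y-Y\|_{\cY_0}+\|\omega_+-\omega\|\lesssim\Delta,\qquad \|E(y,\omega_+)\|_{\cF_0}\lesssim\Delta^2 .
\]
Then there is $Y_+$ with $\|Y_+-Y\|_{\cY_1}\lesssim\Delta$ and $\|E(Y_+,\omega_+)\|_{\cF_1}\lesssim\Delta^2$.
\end{lemma}

\begin{proof}
We have $E=\mathcal N-\mathcal G$, where $\mathcal G(Y)=(\eta_{xx},(\mu\phi_x)_x)$. Solving first for $\eta$ and then for $\phi$ shows that $\mathcal G:\cY_j\to\cF_j$ is an analytic diffeomorphism near $0$, for $j=0,1$. Define $Y_+$ by $\mathcal G(Y_+)=\mathcal N(y,\omega_+)$. Then $\|\mathcal G(Y_+)-\mathcal G(Y)\|_{\cF_1}\lesssim\Delta$, which gives the first bound. Also $\mathcal G(Y_+)-\mathcal G(y)=E(y,\omega_+)$, so $\|Y_+-y\|_{\cY_0}\lesssim\Delta^2$. Finally $E(Y_+,\omega_+)=\mathcal N(Y_+,\omega_+)-\mathcal N(y,\omega_+)$.
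\end{proof}

\section{The Linearized Equations and the T\"oplitz--Lipschitz Property}

\subsection{Definitions}

The Dirichlet operator $L=-\pa_x^2+2/c^2$ on $L^2(0,\pi/2)$ has form domain $H^1_0$, by Hardy's inequality. Its eigenfunctions are $\psi_b=\tan x\;e_b(x)$, with eigenvalues $b^2$. Put
\[
\cH=L^2\times H^{-1},\qquad \cH^1=H^1_0\times L^2,\qquad \cA_0(\psi,\chi)=(\chi,-L\psi),
\]
with norms defined by $L$. Here $\cH^1$ is the energy space. With $b$ as in \eqref{modes}, the vectors $\be_b=(\psi_b,\mi b\psi_b)/(\sqrt2\|\psi_b\|)$ form an orthonormal basis of $\cH$, and $\cA_0\be_b=\mi b\,\be_b$.

\begin{definition}
$\fB$ is the Banach algebra of bounded operators $\cH\to\cH^1$.
\end{definition}

The matrix of $P\in\fB$ satisfies $|P_{b+j,b'+j}|\le\|P\|_\fB/|b+j|$. This is the T\"oplitz--Lipschitz condition of \cite{Lou} with limit zero. We do not assume exponential decay off the diagonal. The following elementary fact, of a type used in \cite{Po}, replaces it.

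\begin{lemma}\label{schur}
If $\sum_{b'}|d_{bb'}|^2\le D^2$ for every $b$, then $\|(d_{bb'}P_{bb'})\|_\fB\le D\|P\|_\fB$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $\sum_bb^2|\sum_{b'}d_{bb'}P_{bb'}z_{b'}|^2\le D^2\sum_{b'}|z_{b'}|^2\sum_bb^2|P_{bb'}|^2$.
\end{proof}

\subsection{The linearized equations}

For the rest of this section, $Y$ and $\pa_\theta Y$ are small in $\cY_1$. Let $\cD$ be the linearization at $\bY$ of the three components $\bE_1(\pa_t,\pa_x)$, $\bE_2(\pa_t,\pa_x)$, $\bE_3(\pa_x)$. It acts on arbitrary variations of $(\rho,\alpha,\phi,m)$. The forms $\bE_j$ do not depend on coordinates. Hence, for every vector field $X=X^0\pa_t+X^1\pa_x$, the Lie derivative satisfies
\begin{equation}\label{cov}
\cD(\Lie_X\bY)=\big((X^0E_1)_t+(X^1E_1)_x,\ (X^0E_2)_t+(X^1E_2)_x,\ X^0_xQ\big).
\end{equation}
This algebraic identity also holds for complex fields. By mollification it holds in distributions when $\rho,\phi$ are $C^2$ and $\alpha,m,X$ are $C^1$ in the open strip.

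We consider variations $(0,\,n\,dt,\,u,\,M)$ with $M|_{x=0}=0$ and $n|_{x=\pi/2}=0$. The induced variations of $\Phi,\Pi$ satisfy $\hat\Phi\rho_x+\hat\Pi\rho_t=u_x$ and $\hat\Phi\rho_t+\hat\Pi\rho_x=u_t-\Pi n$. So the equation $\cD(0,n\,dt,u,M)=f$ reads
\begin{equation}\label{lin}
\begin{aligned}
-n_x+G\rho_xn+WA^{-2}JM&=f_1,\\
(\mu p)_t-\big(\mu(u_x+\Phi n)\big)_x&=f_2,\qquad\qquad p=u_t-\Pi n,\\
M_x+\nu\Theta_1M-2\mu A(\Phi u_x+\Pi p)&=f_3 .
\end{aligned}
\end{equation}
Put $\kappa=\tan\rho$, and identify $(u,p)$ with $z=(\psi,\chi)=(\kappa u,\ \kappa p+\kappa_tu)$. At each time, the third and first equations determine $M$ and $n$ linearly from $z$ and $f$. Write $n=n_z+n_f$ accordingly.

\begin{proposition}\label{TL}
The system \eqref{lin} is equivalent to $z_t=\cA z+\mathfrak f$, where $\cA=\cA_0+P$ and $\mathfrak f$ is linear in $f$. The operator $P$ lies in $\fB$, is analytic in $(\omega,Y,\pa_\theta Y)$, is affine in $\pa_\theta^2Y$, and vanishes for $Y=0$. If $f\in\cF_1\times[s^2]$, then $\mathfrak f\in\cH^1$. If in addition $z\in\cH^1$, then $n\in[1]$. These linear maps are bounded.
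\end{proposition}

\begin{proof}
Dividing the second equation by $\kappa$ gives
\begin{equation}\label{zeq}
\psi_t=\chi+\kappa\Pi n,\qquad \chi_t=-L\psi+V\psi+(\kappa_t\Pi+\kappa_x\Phi)n+(\kappa\Phi n)_x+f_2/\kappa .
\end{equation}
The third equation becomes
\[
M_x+\nu\Theta_1M=2A\big(\kappa\Phi\,\psi_x-(\kappa_t\Pi+\kappa_x\Phi)\psi+\kappa\Pi\,\chi\big)+f_3 .
\]
By Lemma \ref{weights}, $\kappa\Phi$ and $\kappa\Pi$ lie in $[sc]$ and have bounded derivatives, and $\kappa_t\Pi+\kappa_x\Phi\in[s]$.

Let $f=0$ and $z\in\cH$, and write $\chi=\pa_x\chi^\flat$ with $\chi^\flat\in L^2$. An integrating factor and an integration by parts give
\[
|M|\le Cs(|\psi|+|\chi^\flat|)+C\int_0^x(|\psi|+|\chi^\flat|),\qquad |n|\le C\int_x^{\pi/2}\frac{|M|}{s^2}.
\]
Hardy's inequality and its dual show that $M/s$, $n$ and $sn_x$ lie in $L^2$. Thus $\kappa\Pi n\in H_0^1$, and the terms containing $V$ or $n$ in the equation for $\chi$ lie in $L^2$. This proves $P\in\fB$. The dependence on $Y$ follows from Lemma \ref{weights}.

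If $z\in\cH^1$, then $M\in[s^{3/2}]$ by Cauchy--Schwarz, so $n_z$ is bounded. Finally, $f\in\cF_1\times[s^2]$ gives $\pa_xn_f\in[s]$ and $f_2/\kappa\in[1]$.
\end{proof}

\subsection{Tangent vectors}

Let $\cX\subset\cH^1$ be the space of pairs $(u,p)$ with $u_x\in[sc^2]$, $u(\pi/2)=0$ and $p\in[c^3]$. Write $\pa_i=\pa_{\theta_i}$. Given a function $g(\theta)$, define a function $\zeta_i$ and a vector field $X_i$ by
\begin{equation}\label{zeta}
d\rho(X_i)=\pa_i\rho,\quad \alpha(X_i)=\zeta_i,\qquad \pa_x\zeta_i+X_i^0\,\Box\rho=\pa_i\rho_t,\quad \zeta_i|_{x=\pi/2}=\pa_ig .
\end{equation}
This is a linear ordinary differential equation for $\zeta_i$, with bounded coefficients. Put
\[
u_i=\pa_i\phi-X_i\phi,\qquad n_i=\pa_i\rho_x-\pa_t\zeta_i+X_i^1\,\Box\rho,\qquad p_i=\pa_tu_i-\Pi n_i,
\]
and let $z_i$ correspond to $(u_i,p_i)$.

\begin{lemma}\label{tangent}
Suppose that $\rho_x(\theta,\pi/2)-g_t$ is constant and $\|g\|\lesssim1$. Then $\mathbf V_i:=\pa_i\bY-\Lie_{X_i}\bY$ has the form $(0,n_i\,dt,u_i,M_i)$ considered above, and
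\[
\|z_i\|_\cX\lesssim1,\qquad \|\pa_tz_i-\cA z_i\|_\cH\lesssim\|E\|_{\cF_1}.
\]
\end{lemma}

\begin{proof}
Cartan's formula gives $\Lie_{X_i}\alpha=d\zeta_i+\Box\rho\,(X_i^0dx-X_i^1dt)$. This gives the form of $\mathbf V_i$, and $n_i(\pi/2)=0$ by the hypothesis on $g$. From
\[
X_i^0=(\rho_x\zeta_i-\rho_t\pa_i\rho)/J,\qquad X_i^1=(\rho_x\pa_i\rho-\rho_t\zeta_i)/J
\]
we see that $X=X_i$ satisfies
\begin{equation}\label{Xclass}
X^0,X^1_x\in[1],\qquad X^1,X^0_x\in[sc].
\end{equation}
For any such field, Lemma \ref{weights} gives $(X\rho,X\phi)\in\cY_0$ and $Xm\in[s^3]$. This proves the first bound.

By \eqref{cov}, $\mathbf V_i$ solves \eqref{lin} with a source that is the sum of two parts, both of size $\lesssim\|E\|_{\cF_1}$. One lies in $\cF_1\times[s^2]$. The other is $-\pa_x(X^1_iE_1,X_i^1E_2,0)$. For the latter, $n_f$ is bounded after an integration by parts, and $f_2/\kappa\in H^{-1}$ because $X_i^1E_2\in[s^3c]$. Now use \eqref{zeq}.
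\end{proof}

The same construction, with the boundary value of $\zeta$ obtained by integration in $t$, brings any regular linearized solution into the form \eqref{lin}. So this form is only a choice of gauge.

\section{A KAM Theorem}

We call $b$ \emph{tangential} if $|b|\le5$, and \emph{normal} otherwise. Let $\omega^*=(3,5)$. Let $R(\theta)$ multiply $\be_{\pm3}$ by $\me^{\pm\mi\theta_1}$ and $\be_{\pm5}$ by $\me^{\pm\mi\theta_2}$, and fix the other $\be_b$. Let $S(\psi,\chi)=(\psi,-\chi)$, so that $S\be_b=\be_{-b}$. If $Y$ is even in $\theta$, then $\cA(-\theta)S=-S\cA(\theta)$.

A \emph{normal form} is a real operator, independent of $\theta$, such that
\[
B=N\oplus\diag(\mi\Omega_b)_{|b|\ge7},\qquad B-\cA_0\in\fB,\qquad BS=-SB .
\]
Here $N$ is a $4\times4$ matrix on the tangential modes. The $\Omega_b$ are then real, and
\begin{equation}\label{asym}
|\Omega_b-b|\le\|B-\cA_0\|_\fB/|b|\qquad(|b|\ge7).
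\end{equation}
We put $\Omega_b=0$ for tangential $b$. The \emph{divisors} of $(\omega,B)$ are
\[
k\cdot\omega-j\quad(k\in\Z^2\setminus\{0\},\ j\in2\Z),\qquad k\cdot\omega-\Omega_b+\Omega_{b'}\quad(k\in\Z^2).
\]
In the second family we omit $k=0$ when $b=b'$ or when $b,b'$ are both tangential.

A \emph{state} is a quadruple $\cS=(Y,\omega,U,B)$, real for real $\theta$, with the following properties. The function $Y\in\cY_1$ is even in $\theta$, and $B$ is a normal form. The operator $U\in I+\fB$ is invertible, $U(-\theta)S=SU(\theta)$, and
\begin{equation}\label{conj}
U_t=\cA U-U(B+K)\quad\text{on }\cH^1,\qquad\text{for some }K(\theta)\in\fB .
\end{equation}
The \emph{error} of the state is $\|E(Y,\omega)\|_{\cF_1}+\|K\|_\fB$.

Suppose that for each small $h$ a state $\cS_0$ is given on $|\mathrm{Im}\,\theta|<2$, smooth in $\xi\in[h,2h]^2$. We make the following assumptions as $h\to0$.
\begin{description}
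\item[(A1) Smallness.] $Y$, $\omega-\omega^*$ and $U-R$ tend to zero uniformly, and $B-\cA_0$ is bounded in $\fB$. All four have Lipschitz constants $O(h^{-1})$.
\item[(A2) Non-resonance of low modes.] For each $k$ there is $c_k>0$ such that, for small $h$, all divisors with this $k$ have modulus at least $c_kh$.
\item[(A3) Twist.] There are linearly independent $v,v'\in\mathbb R^2$ with $\pa_{\xi_1}\omega=v+o(1)$ and $\pa_{\xi_2}\omega=\xi_1(v'+o(1))$. Uniformly in $b$, $\pa_{\xi_1}\Omega_b=O(1)$ and $\pa_{\xi_2}\Omega_b=O(h)$.
\item[(A4) Embedding.] There is a bounded analytic $g_0(\theta)$ such that $\rho_x(\theta,\pi/2)-\pa_tg_0$ is constant up to $O(h^{10})$. The vectors $z_i$ built from $g_0$ satisfy, in $\cH$ and for real $\theta$,
\[
z_1/\eps\to c_1R(\be_3-\be_{-3}),\qquad z_2/(\eps\delta)\to c_2R(\be_5-\be_{-5}),\qquad c_1c_2\ne0 .
\]
\end{description}

\begin{theorem}\label{KAM}
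There is an absolute constant $n_*$ with the following property. Suppose that (A1)--(A4) hold and the error of $\cS_0$ is at most $h^{n_*}$. Then for small $h$ there are a closed set $\cO_\infty$, with $\mes([h,2h]^2\setminus\cO_\infty)=O(h^3)$, and a state $\cS_\infty$ on $\{|\mathrm{Im}\,\theta|<1/2\}\times\cO_\infty$ such that:
\begin{description}
\item[(i)] $\|\cS_\infty-\cS_0\|\le h^{10}$, $E=0$, $K=0$ and $N^2=0$;
\item[(ii)] every divisor has modulus at least $h^6\la k\ra^{-6}$, where $\la k\ra=\max(1,|k|)$;
\item[(iii)] $\eta$ extends to a smooth odd function of $x\in[-\pi/2,\pi/2]$, and $\phi/c^3$ and $m/s^3$ extend to smooth even functions.
\end{description}
\end{theorem}

\section{Application to the Two Lowest Modes}\label{App}

We construct $\cS_0$ by truncating formal power series in $(\eps,\delta)$. All their coefficients are trigonometric polynomials in the angles. For $\delta=0$, the series of Section \ref{polarsec} is of the type introduced in \cite{MR}.

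\subsection{Interaction coefficients}

Put $m(u,u')=\int_0^\rho\mu(u_\rho u'_\rho+u_\tau u'_\tau)$ and $\la f,f'\ra=\int_0^{\pi/2}Wff'\,d\rho$. Let $m_{a,b}(\rho)\me^{\mi(a+b)\tau}$ be the value of $m(\cdot,\cdot)$ on the modes $a$ and $b$ of \eqref{modes}. With $H_n=\sum_{j=1}^n(-1)^{j-1}/j$, define $a_3=5/2$, $a_\infty=4\log2-1/3$ and
\begin{equation}\label{ab}
a_b=4H_{b-1}-\frac13+\frac2b+\frac8{(b+1)(b+3)}+\frac8{(b-1)(b-3)}\qquad(b\ge5).
\end{equation}
The next two lemmas are proved in the Appendix. The vanishing of the quartic couplings in Lemma \ref{coef}(ii) is an instance of the selection rule of Craps, Evnin and Vanhoof \cite{CEV}.

\begin{lemma}\label{coef}
\emph{(i)} $\int_0^{\pi/2}\mu e_b^2=\pi(b^2-1)/4$ and $\la\rho,m_{b,-b}\ra\in\pi(\Q+\Q\log2)$. If $a+b+a'+b'=0$, then $\la m_{a,b},m_{a',b'}\ra\in\pi\Q$.

\emph{(ii)} For $b\ge3$, $\ \la m_{3,b},\sin(b+3)\rho\ra=\la m_{3,3},m_{b,-b-6}\ra=\la m_{3,b},m_{3,-b-6}\ra=0$.

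\emph{(iii)} $\la\rho,m_{3,-3}\ra=9\pi a_\infty$ and $\la m_{3,-5},\sin2\rho\ra=60\pi$. Moreover
\begin{align*}
\la m_{3,-3},m_{3,-3}\ra+\tfrac12\la m_{3,3},m_{3,3}\ra&=648\pi a_3,\\
\la m_{3,-3},m_{b,-b}\ra+\la m_{3,b},m_{3,b}\ra+\la m_{3,-b},m_{3,-b}\ra&=9\pi b^2(b^2-1)a_b\qquad(b\ge5).
\end{align*}
\end{lemma}

Put $w_b=-9b\,a_{|b|}$, $w=(w_3,w_5)$ and $v=w+9a_\infty\omega^*$. This $v$ is the vector displayed in Theorem \ref{main}, and $\det(w,\omega^*)=144$.

\begin{lemma}\label{arith}
Let $k\in\Z^2$, and let $b,b'$ be normal.
\begin{description}
\item[(i)] If $k\ne0$, then $k\cdot v\ne0$. If also $k\cdot\omega^*=0$, then $k\cdot w\ne0$.
\item[(ii)] If $k\cdot\omega^*=b$, then $k\cdot w\ne w_b$.
\item[(iii)] If $k\cdot\omega^*=b-b'\ne0$, then $k\cdot w\ne w_b-w_{b'}$.
\end{description}
\end{lemma}

\subsection{The formal solution in polar coordinates}\label{polarsec}

We look for a solution of \eqref{polar} of the form $\phi=\eps\varphi(\vartheta,\rho)$, where $\vartheta=\varpi\tau$ and $\varpi=\omega^*+\eps^2\tilde w$. The function $\varphi$ is even in $\vartheta$ and has only harmonics with $k_1+k_2$ odd. Its coefficients lie in $\cos^3\rho\cdot C^\infty_{\rm ev}$, where $C^j_{\rm ev}$ denotes the even $C^j$ functions on $[-\pi/2,\pi/2]$. The equations for $m_\rho$ and $q_\rho$ determine $m$ and $q$ order by order. The equation for $m_\tau$ will follow from \eqref{bianchi}.

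Put $\mathsf L=-\mu^{-1}\pa_\rho\mu\pa_\rho$ and $\pa_*=\omega^*\cdot\pa_\vartheta$. The wave equation becomes
\begin{equation}\label{formal}
(\pa_*^2+\mathsf L)\varphi+\eps^2\big(2(\tilde w\cdot\pa_\vartheta)\pa_*\varphi+\mathcal C(\varphi)\big)+O(\eps^4)=0,
\end{equation}
with coefficients in $\cos^2\rho\cdot C^\infty_{\rm ev}$. Since $q=-\eps^2\int_\rho^{\pi/2}Wm(\varphi,\varphi)+O(\eps^4)$, integration by parts shows that the cubic term satisfies
\begin{equation}\label{cubic}
\int_{\mathbb T^2}\!\int_0^{\pi/2}\mathcal C(\varphi)\,u\,\mu\,d\rho\,d\vartheta=-\int_{\mathbb T^2}\la m(\varphi,\varphi),m(\varphi,u)\ra\,d\vartheta\qquad(\pa_\tau=\pa_*).
\end{equation}

The inverse $\mathsf L^{-1}f=\int_\rho^{\pi/2}\mu^{-1}\int_0^{\rho'}\mu f$ maps $\cos^2\rho\cdot C^j_{\rm ev}$ into $\cos^3\rho\cdot C^{j+1}_{\rm ev}$. By the Fredholm alternative, $\pa_*^2+\mathsf L$ is therefore invertible between our coefficient spaces on the orthogonal complement of
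\[
\mathcal K=\mathrm{span}\{e_b\me^{\mi k\cdot\vartheta}:\ k\cdot\omega^*=b\}.
\]
We project \eqref{formal} on $\mathcal K$ and divide by $\eps^2$. At $\eps=0$ this equation has rational coefficients, by Lemma \ref{coef}(i). By \eqref{cubic} and Lemma \ref{coef}(ii),(iii), it is solved by $\varphi_0=e_3\cos\vartheta_1$ and $\tilde w_1=w_3$.

Consider the linearization of this equation at $\varphi_0$ and $\tilde w=w$. By Lemma \ref{coef}(ii) it does not couple different values of $|b|$. For $|b|\ge5$ it multiplies $e_b\me^{\mi k\cdot\vartheta}$ by $-2b(k\cdot w-w_b)$. By Lemma \ref{arith}, this vanishes only for $k=\pm(0,1)$. On the pair $e_3\me^{\mi k\cdot\vartheta\pm\mi\vartheta_1}$, where $k\cdot\omega^*=0$, its matrix is
\[
\begin{pmatrix}c_0-6k\cdot w&c_0\\c_0&c_0+6k\cdot w\end{pmatrix}
\]
for some constant $c_0$, because $\pa_{\vartheta_1}\varphi_0$ is in the kernel. The determinant $-36(k\cdot w)^2$ vanishes only for $k=0$.

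Write $\varphi=\varphi^{\rm e}+\delta\varphi^{\rm o}$ according to the parity of $k_2$, and split the equation in the same way. Fix the coefficient of $e_3\cos\vartheta_1$ in $\varphi^{\rm e}$, and that of $e_5\cos\vartheta_2$ in $\varphi^{\rm o}$, to be $1$. The resulting system depends only on $(\eps^2,\delta^2)$. At the origin it has the solution $\varphi^{\rm e}=\varphi_0$, $\varphi^{\rm o}=e_5\cos\vartheta_2$, $\tilde w=w$. Its Jacobian there is block triangular and invertible, with $\tilde w_1,\tilde w_2$ replacing the two fixed coefficients. Hence it has a unique formal solution. For $\delta=0$ this solution does not depend on $\vartheta_2$. For $\eps=0$,
\begin{equation}\label{wprime}
\tilde w=w+\delta^2w'+O(\delta^4),\qquad w'\in\Q^2 .
\end{equation}

\subsection{The formal conformal coordinates}

We set $t\mp x=\varrho\tau\mp\rho+\beta(\vartheta,\pm\rho)$, where $\varrho=1+\eps^2\tilde\varrho$ is constant. These two functions are null if
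\[
\varrho+\varpi\cdot\pa_\vartheta\beta+\me^q(\beta_\rho-1)=0,\qquad |\rho|\le\pi/2 .
\]
We require that $\beta(\vartheta,\pi/2)=\beta(\vartheta,-\pi/2)$, that $\beta$ is odd in $(\vartheta,\rho)$, and that it has only harmonics with $k\cdot\omega^*$ even, as $q$ does.

In the variables $(\vartheta'=\vartheta-\omega^*\rho,\ \rho)$ the leading operator is $\pa_\rho$. Its kernel consists of the functions $f(\vartheta')$, and its range of the functions with zero mean in $\rho$. Taking this mean and dividing by $\eps^2$ gives, at $\eps=0$,
\begin{equation}\label{eik}
\tilde\varrho+\tilde w\cdot\pa f-\bar q\,(1+\omega^*\cdot\pa f)=0 .
\end{equation}
Here $\bar q(\vartheta')$ is the mean of $q/\eps^2$. A term $m_{a,b}\cos(k\cdot\vartheta)$ of $m(\varphi,\varphi)$, with $j=k\cdot\omega^*$, contributes $-\frac2\pi\la m_{a,b},\frac{\sin j\rho}j\ra\cos(k\cdot\vartheta')$ to $\bar q$. For $j=0$ the quotient is read as $\rho$. So Lemma \ref{coef} gives
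\[
\bar q=-9a_\infty-60\,\delta\cos(\vartheta_2'-\vartheta_1')+O(\delta^2),
\]
and the $\delta^2$ coefficient of the average of $\bar q$ is some $\bar q_2\in\Q+\Q\log2$.

At $\delta=0$, \eqref{eik} has the solution $f=0$, $\tilde\varrho=-9a_\infty$. Its linearization is $(\tilde\varrho,f)\mapsto\tilde\varrho+v\cdot\pa f$, which is invertible by Lemma \ref{arith}(i). So the formal series $\beta$ and $\varrho$ exist. The next two orders of \eqref{eik} give, at $\eps=0$,
\[
f=-\frac{60\,\delta}{v_2-v_1}\sin(\vartheta_2'-\vartheta_1')+O(\delta^2),\qquad \tilde\varrho=-9a_\infty+\delta^2\Big(\bar q_2+\frac{3600}{v_2-v_1}\Big)+O(\delta^4).
\]
Put $\omega=\varpi/\varrho$. Then
\begin{equation}\label{omega}
\omega=\omega^*+\eps^2\big(v+\delta^2v'+O(\delta^4)+O(\eps^2)\big),\qquad v'=w'-\Big(\bar q_2+\frac{3600}{v_2-v_1}\Big)\omega^* .
\end{equation}

Since $\beta$ has no constant term, the change of coordinates can be inverted formally:
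\[
\rho=x+\eta(\theta,x),\qquad \tau=t/\varrho+g(\theta,x),\qquad \vartheta=\theta+\varpi g(\theta,x),\qquad\theta=\omega t .
\]
Because $t\pm x$ are null, $\me^qd\tau=\rho_xdt+\rho_tdx$. We thus obtain a formal solution $Y$ of $E(Y,\omega)=0$, even in $\theta$. The coefficients of $\eta$ are smooth, odd in $x$, and zero at $\pi/2$. Those of $\phi$ lie in $c^3C^\infty_{\rm ev}$. Since $\eta_{xx}=\eta_{tt}+GJ$, the coefficients of $Y$ lie in $\cY_1$. Everything is invariant under $(\delta,\theta_2)\mapsto(-\delta,\theta_2+\pi)$.

\subsection{The formal normal form}

Proposition \ref{TL} now gives a formal series $P$ in $(\eps^2,\delta)$, with coefficients in $\fB$ and no constant term. After conjugation by $R$, the constant term of the system is $B^*=\diag(\mi\Omega_b^*)$. Here $\Omega^*_b=b$ for normal $b$, and $\Omega_b^*=0$ otherwise.

Call a matrix entry $\me^{\mi k\cdot\theta}F_{bb'}$ \emph{resonant} if $k\cdot\omega^*=\Omega_b^*-\Omega^*_{b'}$. For the other entries, the two sides differ by a nonzero integer. So by Lemma \ref{schur}, formal averaging in $I+\fB$ conjugates the system to $B^*+Z$, with $Z$ resonant.

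The first terms of $Z$ can be read off from known solutions. Suppose that $\me^{\mi\lambda t}y(\theta)$ solves the averaged system, where $\lambda$ has constant term $j\in\Z$. Let $y^\flat$ be the projection of $y$ on the kernel of $\omega^*\cdot\pa_\theta+\mi j-B^*$. This projection commutes with $Z$, so
\begin{equation}\label{read}
Zy^\flat=\big((\omega-\omega^*)\cdot\pa_\theta+\mi(\lambda-j)\big)y^\flat .
\end{equation}

For $\eps=0$ the system is the equation $\psi_{\tau\tau}-\psi_{\rho\rho}+2\psi/\cos^2\rho=0$, written in the coordinates $(t,x)$. Its solutions $\me^{\mi b\tau}\psi_b(\rho)$ have $\lambda=b$ and $y^\flat=R^{-1}\be_b+O(\delta)$, up to a constant factor. By \eqref{read}, the lowest term of $Z|_{\eps=0}$ annihilates every $\be_b$. Hence $Z|_{\eps=0}=0$, and
\[
Z=\eps^2\big(Z_0+O(\delta)+O(\eps^2)\big).
\]

Now let $\delta=0$. The linearization of \eqref{polar} and the system \eqref{lin} both consist of two parts. One is the operator $u\mapsto d(\mu*du)$, where $*$ exchanges $d\rho$ and $\alpha$, and it does not depend on coordinates. The other contains the variation of $\alpha$. It is $O(\eps^2)$, with the same leading coefficient in both systems. So a solution of the first system solves the second modulo $\eps^4$.

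By Section \ref{polarsec}, for $|b|\ge5$ the first system has solutions $\me^{\mi(b+\eps^2w_b)\tau}(e_b+\eps^2u_b(\vartheta_1,\rho))$ modulo $\eps^4$. Thus \eqref{read} gives $Z_0\be_{\pm5}=0$ and
\[
Z_0\be_b=\mi r_b\be_b,\qquad r_b=w_b+9a_\infty b\qquad(|b|\ge7).
\]
The solution $\eps^{-1}\pa_{\vartheta_1}\phi$ gives $Z_0(\be_3-\be_{-3})=0$. The solution $\pa_\eps\big(\phi(\varpi\tau,\rho)\big)$ has leading term $\varphi_0$, and its secular term is a multiple of $\tau$ times the previous solution. The same projection shows that $Z_0(\be_3+\be_{-3})$ is a multiple of $\be_3-\be_{-3}$. Therefore $Z_0=N_0\oplus\diag(\mi r_b)$ with $N_0^2=0$. We put $r_b=0$ for tangential $b$.

We next conjugate by resonant transformations. After division by $\eps^2$, the homological operator at each order is $v\cdot\pa_\theta-\ad Z_0$. On resonant entries its eigenvalues are $\mi(k\cdot v-r_b+r_{b'})$, and $a_\infty$ cancels in this expression. By Lemma \ref{arith}, these eigenvalues vanish only on the entries allowed in a normal form. Since $Z_0\in\fB$ we have $r_b\to0$, and $k\cdot v\ne0$ for $k\ne0$. So, over the remaining resonant entries,
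\begin{equation}\label{gap}
\inf_{b,b'}|k\cdot v-r_b+r_{b'}|>0\qquad\text{for each fixed }k .
\end{equation}
For fixed $k$, each row has at most four resonant entries. Hence, by Lemma \ref{schur} and the nilpotency of $\ad N_0$, all these homological equations can be solved in $\fB$.

We obtain formal series $U$ and $B$, with the symmetries of a state, which satisfy \eqref{conj} with $K=0$. The homological equations also show that the coefficients of $[\cA_0,U]$ lie in $\fB$. By the symmetry in $\delta$, each $\Omega_b-\Omega^*_b$ is $\eps^2$ times a series in $(\eps^2,\delta^2)$ with constant term $r_b$.

\subsection{Proof of Theorem \ref{main} and Corollary \ref{stab}}

Truncate $Y,\omega,U,B$ at a fixed order. By Lemma \ref{weights} and Proposition \ref{TL}, this gives a state $\cS_0$ with error at most $h^{n_*}$, if the order is large enough.

\emph{Verification of (A1) and (A2).} The state is polynomial in $(\eps,\delta)$, which gives (A1). Each divisor is an integer at $\xi=0$. If this integer is zero, the divisor equals $\xi_1(k\cdot v+O(h))$ or $\xi_1(k\cdot v-r_b+r_{b'}+O(h))$, uniformly in $b,b'$. So (A2) follows from \eqref{gap} and Lemma \ref{arith}(i).

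\emph{Verification of (A3).} Only the independence of $v$ and $v'$ is not yet proved. By \eqref{omega},
\[
\det(v,v')=\det(v,w')-144\,\bar q_2-\frac{144\cdot3600}{72\log2-99}.
\]
By \eqref{wprime}, the first two terms lie in $\Q+\Q\log2$. If the determinant vanished, $\log2$ would be algebraic, contrary to the Hermite--Lindemann theorem.

\emph{Verification of (A4).} For the formal solution, $\alpha=\me^qd\tau$ gives $\rho_x=\me^q(1/\varrho+g_t)$ and $\rho_t=\me^qg_x$. As $q=0$ on the boundary, we may take for $g_0$ the truncation of $g(\cdot,\pi/2)$. Both $q$ and $\Box\rho$ are $O(\eps^2)$, so \eqref{zeta} shows that $\zeta_i-\pa_ig$ and $n_i$ are $O(\eps^2)$. For $i=2$ they are $O(\eps^2\delta)$, since nothing depends on $\theta_2$ when $\delta=0$. By the chain rule,
\[
u_i=\eps\,(\pa_{\vartheta_i}\varphi)(\vartheta,\rho)+\Pi\,(\me^q\pa_ig-\zeta_i).
\]
Hence $u_1/\eps\to-e_3\sin\theta_1$ and $u_2/(\eps\delta)\to-e_5\sin\theta_2$. The quotients $p_1/\eps$ and $p_2/(\eps\delta)$ tend to the time derivatives of these limits. This is (A4).

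Theorem \ref{KAM} now gives solutions of $E=0$, and hence of \eqref{ESF} by \eqref{Q}. They are smooth at the centre, because $J/A$ and $\sin^2\rho/x^2$ are smooth, even in $x$, and equal at $x=0$. Together with the closeness to $\cS_0$, this proves (i) and (ii).

At the centre, $\Pi$ is the proper time derivative of $\phi$, and $e_3(0)=-8$, $e_5(0)=-24$. The map $\theta\mapsto(\phi,\Pi)(\theta,0)$ therefore has Jacobian
\[
\eps^2\delta\,\big(960\sin\theta_1\cos\theta_2-576\cos\theta_1\sin\theta_2+o(1)\big).
\]
Its image has interior points, and $\omega t$ is dense in $\mathbb T^2$. This proves (iii).

By (A3), the derivative of the truncated frequency map, in the variables $(\xi_1,h\xi_2)$ and the basis $v,v'$, is $\diag(1,\xi_1/h)+o(1)$. So the final frequency map is bi-Lipschitz on $\cO_\infty$, which proves (iv).

The solutions of the linearized equation are $z(t)=U(\omega t)\me^{tB}U(0)^{-1}z(0)$, where $\me^{tB}=(I+tN)\oplus\diag(\me^{\mi\Omega_bt})$. By Lemma \ref{tangent} and Theorem \ref{KAM}(ii), the vectors $U^{-1}z_i$ are constant and tangential. By Lemma \ref{nil} below, their span contains the range of $N$. This proves the corollary. \qed

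\section{Proof of the KAM Theorem \ref{KAM}}

\subsection{Basic strategy}

We apply Newton's method to $E=0$ and $K=0$ together, with approximate inverses in the sense of Zehnder \cite{Ze}. The approximate reduction \eqref{conj} lets us solve \eqref{lin}, and \eqref{cov} lets us return to conformal coordinates. We then update $U$ and $B$. As in \cite{BB}, the tangential modes are controlled by the derivatives of the approximate torus.

In the next subsection, $\cS$ is a state on a strip with $1/2<r\le1$, and $h$ is small. We assume that
\begin{equation}\label{adm}
\|\cS-\cS_0\|+\|\pa_\theta(Y-Y_0)\|_{\cY_1}\le h^{10},\qquad |\text{every divisor}|\ge h^6\la k\ra^{-6},
\end{equation}
and that the error of $\cS$ is at most $\Delta\le(\sigma h)^C$, with $C$ large. The reciprocal of a divisor then has norm at most $(\la k\ra/h)^C$, including its Lipschitz constant.

\subsection{Solving the homological equations}

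Let $g$ be the zero mean solution of $g_t=\rho_x(\theta,\pi/2)-\text{const}$, and let $z_1,z_2$ be as in Lemma \ref{tangent}. For an $\cH$-valued function $y$, let $\bar y$ be the tangential part of its average over $\mathbb T^2$. Let $T_\pm$ be the eigenspaces of $S$ in the tangential space. Each has dimension two.

\begin{lemma}\label{nil}
The vectors $\overline{U^{-1}z_1}/\eps$ and $\overline{U^{-1}z_2}/(\eps\delta)$ form a basis of $T_-$, and converge to a fixed basis as $h\to0$. Moreover $NT_+\subset T_-$, $\|N|_{T_-}\|\lesssim\Delta$ and $\|N^2\|\lesssim\Delta$.
\end{lemma}

\begin{proof}
The function $u_i$ is odd in $\theta$ and $p_i$ is even. So $z_i(-\theta)=-Sz_i(\theta)$, and the two vectors lie in $T_-$. By (A4) and \eqref{adm}, $\pa_\theta(g-g_0)=O(h^4)$ on a fixed strip. Hence, for real $\theta$, the $z_i$ differ from those of (A4) by $O(h^4)$. This gives the first assertion.

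By Lemma \ref{tangent} and \eqref{conj}, $\|(\pa_t-B)U^{-1}z_i\|_\cH\lesssim\Delta$. Averaging gives $\|N\overline{U^{-1}z_i}\|\lesssim\Delta$. Finally $NT_\pm\subset T_\mp$, because $NS=-SN$.
\end{proof}

\begin{proposition}\label{newton}
There are $\omega_+$ and $Y_+$, with $Y_+$ real and even in $\theta$, such that
\[
\|Y_+-Y\|_{\cY_1}+\|\omega_+-\omega\|\lesssim\Delta,\qquad \|E(Y_+,\omega_+)\|_{\cF_1}\lesssim\Delta^2 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: solution in the energy space.} Take $f=(-E_1,-E_2,0)$ in Proposition \ref{TL}. Then $\|\mathfrak f\|_{\cH^1}\lesssim\Delta$ and $\mathfrak f(-\theta)=-S\mathfrak f(\theta)$. For $\lambda\in\mathbb R^2$ write $z_\lambda=\lambda_1z_1+\lambda_2z_2$, and define $u_\lambda,p_\lambda,\zeta_\lambda,X_\lambda,\mathbf V_\lambda$ in the same way.

By Lemma \ref{nil} there is $\lambda$, with $\|\lambda\|\lesssim\Delta$, such that $y=U^{-1}(\mathfrak f-z_\lambda)$ has $\bar y=0$. Apply $(\pa_t-B)^{-1}$ to the normal part of $y$, and $\pa_t^{-1}+N\pa_t^{-2}$ to its tangential part. Let $z$ be $U$ times the result. Since $\|K\|+\|N^2\|\lesssim\Delta$,
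\begin{equation}\label{step1}
\|z\|_{\cH^1}\lesssim\Delta,\qquad \|z_t+z_\lambda-\cA z-\mathfrak f\|_{\cH^1}\lesssim\Delta^2,\qquad z(-\theta)=Sz(\theta).
\end{equation}

\emph{Step 2: pointwise bounds.} Define an affine map $\cT(u,p)=(\tilde u,\tilde p)$ as follows. Compute $n$ from $(u,p)$ and $f$, and put
\[
\tilde u_x=-\Phi n+\frac1\mu\int_0^x\big((\mu p)_t+\mu p_\lambda-f_2\big),\qquad \tilde u(\tfrac\pi2)=0,\qquad \tilde p=\tilde u_t+u_\lambda-\Pi n .
\]
For $F\in L^2$, the Cauchy--Schwarz inequality gives $\mu^{-1}\int_0^x\kappa F\in[s^{-1/2}c^{3/2}]$. The primitive $u$ of this function that vanishes at $\pi/2$ lies in $[c^{5/2}]$. It is the only solution of $(\mu u_x)_x=\kappa F$ with $\kappa u\in H^1_0$.

This has two consequences. First, \eqref{step1} implies $\|z-\cT z\|_{\cH^1}\lesssim\Delta^2$. Second, since $n$ is bounded, $\cT$ maps $\cH^1$ to pairs in $\cH^1$ with $\tilde p\in[c^{5/2}]$. For such pairs the integrand in the definition of $\cT$ lies in $[s^2]$. Hence $\cT^2$ maps $\cH^1$ to $\cX$, and the same is true of its linear part. We conclude that
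\[
\|\cT^2z\|_\cX\lesssim\Delta,\qquad\|\cT^3z-\cT^2z\|_\cX\lesssim\Delta^2 .
\]
Let $(u,p)=\cT^3z$, and let $n,M$ be computed from $\cT^2z$ and $f$. Then $p=u_t+u_\lambda-\Pi n$. Substitution in \eqref{lin} shows that $\mathbf V=(0,n\,dt,u,M)+t\mathbf V_\lambda$ satisfies
\begin{equation}\label{step2}
\big\|\cD\mathbf V|_{t=0}-f\big\|_{\cF_1\times[s^2]}\lesssim\Delta^2 .
\end{equation}

\emph{Step 3: return to conformal coordinates.} Let $\tilde X=X+\lambda_0t\,\pa_t$, where the vector field $X(\theta,x)$ and the constant $\lambda_0$ are to be chosen. Consider the variation
\[
\hat\bY=\mathbf V+\Lie_{tX_\lambda}\bY+\Lie_{\tilde X}\bY=\big(0,(n+\zeta_\lambda)dt,u,M\big)+t\,\lambda\cdot\pa_\theta\bY+\Lie_{\tilde X}\bY .
\]
Put $D_0=\lambda_0+X^0_t-X^1_x$ and $D_1=X^0_x-X^1_t$. A direct computation shows that $\hat\alpha=\hat\rho_xdt+\hat\rho_tdx$ if and only if
\[
\rho_xD_0-\rho_tD_1=-n-\zeta_\lambda,\qquad \rho_xD_1-\rho_tD_0=\lambda\cdot\pa_\theta\rho .
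\]
These equations determine $D_0\in[1]$, even in $\theta$, and $D_1\in[sc]$, odd in $\theta$. Both are $\lesssim\Delta$.

We solve for $X$ with $X^1=0$ at both ends. Each Fourier mode $k$ satisfies a constant coefficient system in $x$. Its homogeneous solution with $X^1(0)=0$ is $(\cos(k\cdot\omega\,x),\ \mi\sin(k\cdot\omega\,x))$. For $k\ne0$, the condition at $\pi/2$ therefore costs a division by $\sin(\pi k\cdot\omega/2)$, which \eqref{adm} controls. For $k=0$ it holds if $\lambda_0$ is the mean of $D_0$. So we obtain $X$ and $\lambda_0$ of size $\lesssim\Delta$, with $X^0$ odd and $X^1$ even in $\theta$. The equations for $X$ give \eqref{Xclass}, with bounds $\lesssim\Delta$.

Put $\hat Y=(X\rho,\ u+X\phi)$ and $\hat\omega=\lambda+\lambda_0\omega$, so that $\|\hat Y\|_{\cY_0}+\|\hat\omega\|\lesssim\Delta$. We have $(\hat\rho,\hat\phi)=\hat Y+t\,\hat\omega\cdot\pa_\theta Y$. This is exactly the variation of $Y(\theta+\omega t)$ caused by the increment $(\hat Y,\hat\omega)$. By \eqref{cov} and \eqref{step2},
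\[
\big\|\cD\hat\bY|_{t=0}-f\big\|_{\cF_0\times[s^2]}\lesssim\Delta^2 .
\]
The third component shows that $\hat m$ differs from the induced variation of $m$ by $\lesssim\Delta^2$ in $[s^3]$. This difference changes the first component by $\lesssim\Delta^2$ in $[sc]$. Hence $\|E+DE\,(\hat Y,\hat\omega)\|_{\cF_0}\lesssim\Delta^2$.

By Taylor's formula, $\|E(Y+\hat Y,\omega+\hat\omega)\|_{\cF_0}\lesssim\Delta^2$. Lemma \ref{regain}, with $\omega_+=\omega+\hat\omega$, completes the proof.
\end{proof}

\begin{proposition}\label{reduce}
There are $U_+$ and $B_+$ such that $\cS_+=(Y_+,\omega_+,U_+,B_+)$ is a state, with $\|\cS_+-\cS\|\lesssim\Delta$ and $\|K_+\|_\fB\lesssim\Delta^2$.
\end{proposition}

\begin{proof}
For $(Y_+,\omega_+)$, the identity \eqref{conj} holds with $K$ replaced by
\[
\tilde K=K+U^{-1}\big((P_+-P)U-\hat\omega\cdot\pa_\theta U\big).
\]
By Proposition \ref{TL}, $\|\tilde K\|_\fB\lesssim\Delta$. Let $\hat B$ consist of the tangential block and the normal diagonal of the average of $\tilde K$.

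The operator $\mathcal M=\omega\cdot\pa_\theta-\ad\diag(\mi\Omega_b)$ multiplies each remaining entry by $\mi$ times a divisor. By \eqref{asym} and \eqref{adm}, the reciprocals of these divisors and their difference quotients in $\xi$ satisfy the hypothesis of Lemma \ref{schur} with $D=(\la k\ra/h)^C$. So $\|\mathcal M^{-1}\|\lesssim1$ on those entries. Also $\mathcal M$ commutes with $\ad N$. Put
\[
F=\sum_{j=0}^2\mathcal M^{-j-1}(\ad N)^j(\tilde K-\hat B),\qquad U_+=U(I+F),\qquad B_+=B+\hat B .
\]
Then $\|F\|_\fB\lesssim\Delta$, and substitution in \eqref{conj} gives
\[
(I+F)K_+=\mathcal M^{-3}(\ad N)^3(\tilde K-\hat B)+\tilde KF-F\hat B-\hat\omega\cdot\pa_\theta F .
\]
Every term of $(\ad N)^3$ contains a factor $N^2$. So Lemma \ref{nil} gives $\|K_+\|_\fB\lesssim\Delta^2$. All these operations preserve reality and the symmetry with respect to $S$.
\end{proof}

\subsection{KAM iteration and convergence}

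Put $r_l=\frac12(1+2^{-l})$, $\Delta_l=h^{n_*(3/2)^l}$ and $\cO_{-1}=[h,2h]^2$.

\begin{lemma}[Iterative Lemma]
If $n_*$ is a large enough absolute constant and $h$ is small, there are states $\cS_l$ on $\{|\mathrm{Im}\,\theta|<r_l\}\times\cO_{l-1}$, with errors at most $\Delta_l$, such that
\[
\|\cS_{l+1}-\cS_l\|+\|\pa_\theta(Y_{l+1}-Y_l)\|_{\cY_1}\le\Delta_l^{1/2}.
\]
Here $\cO_l$ is the set of $\xi\in\cO_{l-1}$ at which every divisor of $\cS_l$ has modulus at least $h^6(1+2^{-l})\la k\ra^{-6}$.
\end{lemma}

\begin{proof}
If the states have been constructed up to $\cS_l$, then \eqref{adm} holds for $\cS_l$ on $\cO_l$. Apply Propositions \ref{newton} and \ref{reduce}, with $\sigma$ a small fixed multiple of $2^{-l}$. The increment is at most $h^{-C(l+1)}\Delta_l$, and the new error is at most $h^{-C(l+1)}\Delta_l^2$, with $C$ absolute. For large $n_*$ we have $h^{-C(l+1)}\le\Delta_l^{-1/2}$ for all $l$.
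\end{proof}

On $\cO_\infty=\bigcap_l\cO_l$ the states converge to a state with $E=0$ and $K=0$. It satisfies \eqref{adm}, and $N^2=0$ by Lemma \ref{nil}. This proves (i) and (ii).

To prove (iii), extend $\eta$ as an odd function and $\phi$ as an even function of $x$. The equations read
\[
\eta_{xx}=\eta_{tt}+GJ,\qquad \mu\phi_x=\int_0^x(\mu\phi_t)_t .
\]
The operator $F\mapsto s^{-3}\int_0^xs^2F$ preserves $C^j_{\rm ev}$. We know that $\eta\in C^1$ and $\phi/c^2\in C^0$, so the second equation gives $\phi_x/(sc^2)\in C^0$.

Suppose that $\eta\in C^{j+1}$ and $\phi_x/(sc^2)\in C^j$, analytically in $\theta$. Then $\phi/c^3$, $\Theta_1/s^2$, $m/s^3$ and $GJ$ are $C^j$, and $\phi/c^2$ is $C^{j+1}$. The first equation gives $\eta\in C^{j+2}$. Hence $\mu/\tan^2x$ and $(\mu\phi_t)_t/s^2$ are $C^{j+1}$, and the second equation gives $\phi_x/(sc^2)\in C^{j+1}$. Each step narrows the strip by an arbitrarily small amount. Induction on $j$ proves (iii).

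\subsection{Measure estimate}

We follow the argument of \cite{Lou}. For $l\ge1$ and $\la k\ra\le2^l$, a divisor changes by at most $3\cdot2^l\Delta_{l-1}^{1/2}\le h^62^{-7l}$ from $\cS_{l-1}$ to $\cS_l$. So these values of $k$ remove nothing at step $l$.

For every $k$, one of $|k\cdot v|$ and $|k\cdot v'|$ is at least a fixed multiple of $|k|$. By (A3) and \eqref{adm}, there is therefore a constant $k_0$ with the following property. If $|k|>k_0$, every divisor of $\cS_l$ has difference quotients of modulus at least $h|k|/C$ in one of the two coordinate directions. By Fubini's theorem,
\begin{equation}\label{slab}
\mes\{\xi\in\cO_{l-1}:\ |\text{divisor}|<d\}\le Cd/|k|\qquad(d>0).
\end{equation}
By (A2), the values $|k|\le k_0$ remove nothing at any step.

Fix $|k|>k_0$ and put $d=2h^6|k|^{-6}$. Only divisors with $|j|\le C|k|$ or $|b-b'|\le C|k|$ can be small. We divide them into two groups.

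There are at most $C|k|d^{-1/2}$ such pairs with $\min(|b|,|b'|)\le d^{-1/2}$. By \eqref{slab}, they remove a set of measure at most $Cd^{1/2}$.

For all other pairs, the T\"oplitz--Lipschitz bound \eqref{asym} gives
\[
|k\cdot\omega-\Omega_b+\Omega_{b'}|<d\quad\Longrightarrow\quad|k\cdot\omega-(b-b')|<Cd^{1/2}.
\]
These pairs, together with the divisors $k\cdot\omega-j$, therefore remove only points of the sets $\{|k\cdot\omega-j|<Cd^{1/2}\}$, with $j$ even and $|j|\le C|k|$. By \eqref{slab}, the total measure of these sets is again at most $Cd^{1/2}$.

Summing over $k$ and $l$, we obtain
\[
\mes([h,2h]^2\setminus\cO_\infty)\le Ch^3\sum_{l\ge0}\ \sum_{|k|>2^l}|k|^{-3}=O(h^3).
\]
This completes the proof of Theorem \ref{KAM}. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{coef}}

The functions $e_b$ satisfy $\mathsf Le_b=b^2e_b$ and $\mu e_b'=-\tan\rho\,\big(e_b+(b^2-1)\cos b\rho\big)$ for every real $b$. The first identity gives $(a+b)m_{a,b}=\mu(b\,e_a'e_b+a\,e_ae_b')$. Substituting the second, we get
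\begin{equation}\label{mab}
m_{a,b}=ab\Big[(ab+1)\frac{\sin(a+b)\rho}{a+b}+\frac{\cos2\rho\,\cos(a+b)\rho-\cos(a-b)\rho}{\sin2\rho}\Big].
\end{equation}
The case $a+b=0$ follows by continuity.

Now let $a,b$ be odd, and use $\cos(j-2)\rho-\cos(j+2)\rho=2\sin j\rho\,\sin2\rho$. For $a+b\ne0$, this shows that $m_{a,b}$ is a rational combination of the functions $\sin j\rho$, where $j\equiv a+b\pmod4$ and $j$ lies between $|a+b|$ and $|a-b|$. As special cases of \eqref{mab} we get
\begin{align*}
m_{3,b}&=6b\Big[\frac{b-1}{b+3}\sin(b+3)\rho-\sin(b-1)\rho\Big]&&(b\ne-3),\\
m_{b,-b}&=b^2\big[(b^2-1)\rho+\Sigma_b\big],\qquad \Sigma_b=-2\sum_{j=1}^{(b-1)/2}\sin4j\rho&&(b\ge3).
\end{align*}
Since $m_{b,-b}(\pi/2)=2b^2\int\mu e_b^2$, this gives the norm of $e_b$.

Fej\'er's integral $\int_0^{\pi/2}(1-\cos2j\rho)\sin^{-2}\rho\,d\rho=\pi j$ gives
\begin{equation}\label{min}
\la\sin j\rho,\sin j'\rho\ra=\tfrac\pi2\min(j,j')\qquad\text{for positive even }j\equiv j'\pmod 4 .
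\end{equation}
Thus, for $b\ge3$, we have $\la m_{3,b},\sin j\rho\ra=0$ whenever $j\ge b+3$ and $j\equiv b+3\pmod 4$. This proves (ii). From \eqref{min} we also obtain $\la m_{3,-5},\sin2\rho\ra=60\pi$ and
\[
\la m_{3,\pm b},m_{3,\pm b}\ra=72\pi b^2\,\frac{b\mp1}{b\pm3},\qquad \la\Sigma_3,\Sigma_b\ra=4\pi(b-1).
\]

Next, $\la\rho,\rho\ra=\pi\log2-\pi/4$. The integrals $I_j=\int_0^{\pi/2}\rho\sin2j\rho\,\sin^{-2}\rho\,d\rho$ satisfy $I_0=0$, $I_1=\pi\log2$ and $I_{j+1}-2I_j+I_{j-1}=(-1)^j\pi/j$. Hence
\[
\la\rho,\sin4j\rho\ra=2\pi j(\log2-H_{2j})+\frac{\pi j}{2(4j^2-1)},
\]
and by induction on $b$,
\[
\la\rho,\Sigma_b\ra=-\frac\pi2(b^2-1)(\log2-H_{b-1})-\frac{\pi(b-1)^2}{4b}.
\]
The terms containing $\log2$ cancel in $\la m_{a,-a},m_{b,-b}\ra$, which completes the proof of (i). Finally, these formulas give $\la\rho,8\rho+\Sigma_3\ra=\pi a_\infty$ and
\[
\la m_{3,-3},m_{b,-b}\ra=9\pi b^2(b^2-1)\Big(4H_{b-1}-\frac13+\frac2b\Big)\qquad(b\ge3).
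\]
Adding the values of $\la m_{3,\pm b},m_{3,\pm b}\ra$ gives (iii). \qed

\subsection{Proof of Lemma \ref{arith}}

The vectors $w$ and $\omega^*$ are rational and linearly independent, and $a_\infty$ is irrational. This gives (i).

Put $y_b=b(a_{|b|}-a_3)$, so that $y_5=16/3$. Under the hypotheses of (ii) and (iii), respectively,
\[
k\cdot w-w_b=-9(k_2y_5-y_b),\qquad k\cdot w-w_b+w_{b'}=-9(k_2y_5-y_b+y_{b'}).
\]
So it suffices to show that, for $b\ge b'\ge7$, none of the numbers $y_b$, $y_b+y_{b'}$ and (if $b\ne b'$) $y_b-y_{b'}$ lies in $\frac{16}3\Z$.

From \eqref{ab} we find $y_7=37/15$, $y_9=101/70$ and $y_{11}=109/126$. These numbers are distinct and lie in $(0,8/3)$, which settles the case $b\le11$.

Let $b\ge13$. By Ramanujan's form of Bertrand's postulate \cite{Ra}, the interval $(X/2,X]$ contains at least two primes when $X\ge11$. Take $X=b-1$. The consecutive integers $(b+1)/2$ and $(b+3)/2$ are not both prime, so there is a prime $p$ with $(b+3)/2<p<b$.

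We compute modulo the rationals whose denominators are prime to $p$. The numbers $b\pm1$, $b\pm3$, $b'\pm1$ and $b'\pm3$ are even and smaller than $2p$, so they are prime to $p$. Hence \eqref{ab} gives $y_b\equiv4b/p$. It also gives $y_{b'}\equiv4b'/p$ if $b'>p$, and $y_{b'}\equiv0$ otherwise.

Now $p<b<2p$, so $p\nmid b$. If $b'>p$, then $b+b'$ is even and lies strictly between $2p$ and $4p$, so $p\nmid b+b'$. If $b\ne b'$, then $b-b'$ is even and lies strictly between $0$ and $2p$, so $p\nmid b-b'$. In every case the number in question has the prime $p>3$ in its denominator. \qed

\end{document}
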